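\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\twodots}{\mathinner{\ldotp\ldotp}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}

\begin{document}

\title{Pattern matching in Lempel-Ziv compressed strings in truly subquadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Subquadratic pattern matching in Lempel-Ziv compressed strings}
\institute{}
\maketitle

\begin{abstract}
We want to decide whether an uncompressed pattern of length $m$ occurs in a text of length $N$ given by a Lempel-Ziv parse of size $n$. The best known running time, due to Gawrychowski~\cite{Gaw}, is $\cO(n\log\frac Nn+m)$. For highly compressible texts this is quadratic in $n$, or worse if the parse is self-referential. We give a deterministic word RAM algorithm running in time $\cO(n^{(\omega+1)/2+\epsilon}+m)$ for every parse and every $N$, where $\omega$ is the matrix multiplication exponent. Without self-references the current bounds on matrix multiplication give $\cO(n^{3/2+\epsilon}+m)$, and $\cO(n^{5/4+\epsilon}+m)$ when $\log N=\Theta(n)$. For such parses we match the complexity of a triangle detection problem in the whole range $\log N=n^{\Omega(1)}$. In particular, linear time on $\Theta(\log N)$-bit words would give near-linear triangle detection in dense graphs. In contrast, we achieve linear time once the word size and the input size are at least $\log^cN$, for a constant $c$.
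\end{abstract}

\section{Introduction}

A compressed file is most useful when it can be searched as it is. The basic form of this task is compressed pattern matching. We get a pattern $s$ of length $m$ and a Lempel-Ziv (LZ77, below just LZ) parse of size $n$ describing a text $t$ of length $N$, and we must tell whether $s$ is a substring of $t$. Amir, Benson, and Farach~\cite{ABF} studied the question for the weaker LZW scheme, where linear time is now known~\cite{GawLZW}. For LZ, Farach and Thorup~\cite{FT} obtained $\cO(n\log^2\frac Nn+m)$ time using randomization, and Gawrychowski~\cite{Gaw} obtained $\cO(n\log\frac Nn+m)$ time deterministically. To our knowledge this is still the best bound, and later work on the problem concerned space~\cite{BEGGP}.

The algorithm of~\cite{Gaw} converts the parse into a grammar and then searches the grammar. The second step is settled, as Ganardi and Gawrychowski~\cite{GG} search any straight-line program in linear time. The first step leaves little room either. Bille \emph{et al.}~\cite{Bille26} showed that a logarithmic blowup is unavoidable already for $N$ polynomial in $n$. At the other extreme, where $\log N=\Theta(n)$, there are $2^{\Omega(n^2)}$ different texts, so most of them need grammars of size $\Omega(n^2/\log n)$; compare~\cite{Charikar}. Moreover, \cite{Gaw} proves an $\Omega(n\log N)$ lower bound for algebraic computation trees, which have no division and no bitwise operations.

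We show that on the word RAM the bound can nevertheless be beaten by a polynomial factor. Let $\omega(\alpha)$ be the exponent of multiplying a $q\times q$ matrix by a $q\times q^\alpha$ matrix, let $\omega=\omega(1)$, and let $\mu$ satisfy $\omega(\mu)=1+2\mu$. The table lists the exponent of $n$ in the running times of Theorems~\ref{thm:general} and~\ref{thm:fast}, up to an arbitrarily small $\epsilon>0$. Both algorithms are deterministic and linear in $m$.

\begin{center}
\begin{tabular}{l|c|c|c|c}
parse & \cite{Gaw} & this paper & using \cite{ADVXXZ,LGU} & using \cite{OpenAI,Uzn}\\\hline
arbitrary & unbounded & $(\omega+1)/2$ & $1.69$ & $13/8$\\
no self-references & $2$ & $1+\mu$ & $1.53$ & $3/2$\\
same, $\log N=\Theta(n^\alpha)$, $\alpha\ge\mu$ & $1+\alpha$ & $\omega(\alpha)-\alpha$ & & $1+\frac1{4\alpha}$\\
same, $\log N=\Theta(n)$ & $2$ & $\omega-1$ & $1.38$ & $5/4$
\end{tabular}
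\end{center}

The last column uses two recent preprints, on which our proofs do not depend. The gain does not come from charging unit cost for long words. In the last row, for a short pattern, the bound on bit operations falls from about $n^3$ to $n^{\omega+\epsilon}$.

The bound one would most like is $\cO(n+m)$. We prove it whenever both the word size and $n+m$ are at least $\log^cN$ (Theorem~\ref{thm:wide}). For words of $\Theta(\log N)$ bits we refute it conditionally (Theorem~\ref{thm:lower}). More precisely, for no $\alpha\in(0,1]$ can the exponent $\min(1+\alpha,\omega(\alpha)-\alpha)$ be lowered without beating both known algorithms for a triangle detection problem. For $\alpha=1$ this is ordinary triangle detection. So on such words we do not improve~\cite{Gaw} when $\log N\le n^{\mu}$, and for $n^{\Omega(1)}\le\log N\le n^\mu$ we show why a polynomial improvement would be a surprise.

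\section{Overview of the algorithm}

The leftmost occurrence of $s$ touches a phrase boundary, so only the neighbourhoods of the boundaries matter. We describe each neighbourhood by two pointers, one for each side, which lead to earlier boundaries and carry a shift. We call this a \emph{splicing system}. Initially the neighbourhoods cover the whole text and the shifts have $\Theta(\log N)$ bits. We repeatedly shrink the neighbourhoods, following each pointer further back until it lands close to a boundary again. In the end the shifts have $\cO(\log(nm))$ bits, and the known algorithms finish the job.

Pointers only go backwards, so they make $\cO(n^2)$ moves in total. A move adds two long numbers, but a few leading digits suffice to choose it. Hence we first find the moves from approximations, handling many pointers in one word, and then perform the long additions together as a matrix product. One level of this scheme works for all parses. Without self-references it can be applied recursively.

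Several ingredients are borrowed. Following positions backwards is the winding of~\cite{FT}. Shrinking neighbourhoods of boundaries underlie block trees~\cite{Block}, and splicing systems are a variant of collage systems~\cite{Kida}. Deciding from leading digits and updating the rest by a matrix is the idea of Lehmer's algorithm and the half-GCD algorithm~\cite{Knuth,Schonhage}, which Bell and Schleimer~\cite{BS} recently carried over to train tracks.

\section{Preliminaries}

We use the standard word RAM with word size $w=\Omega(\log N)$. It has addition, subtraction, multiplication, division, shifts and bitwise operations, so $\lfloor\log x\rfloor$ takes constant time~\cite{FW}. (The algorithm of~\cite{Gaw} needs fewer instructions.) Letters are integers bounded by a polynomial in $n+m$, and $\#$ is an extra letter. We assume $m\le N$ and put $L=\lceil\log N\rceil$. The notation $\tO$ hides factors polylogarithmic in $n$, and we rescale $\epsilon$ by constants without notice. Positions are numbered from $0$.

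An LZ parse is a sequence of $n$ triples. Each triple appends to the text a possibly empty copy of a fragment that starts earlier, and then one explicit letter. The nonempty copies and the explicit letters are the \emph{phrases}. A copy is \emph{self-referential} if it overlaps its source. Without such copies $L\le n$. A \emph{straight-line program} (SLP) is a grammar in Chomsky normal form generating a single string. We use the following results.

\begin{lemma}\label{lem:known}
The following can be done deterministically.
\begin{enumerate}
\item[(a)] Detecting $s$ in a text given by any LZ parse, in time $\cO(n\log\frac Nn+m)$~\cite{Gaw}.
\item[(b)] Converting $z$ phrases without self-references, which describe a string of length $M$, into an SLP of size $\cO(z\log M)$ and height $\cO(\log M)$, in time $\cO(z\log M)$~\cite{Rytter}.
\item[(c)] Detecting $s$ in the string generated by an SLP of size $g$, in time $\cO(g+m)$~\cite[Theorem 1]{GG}.
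\item[(d)] Given $q$ concatenations of at most three substrings of $s$, deciding if $s$ occurs in one of them, in time $\cO(q+m)$~\cite[Proposition 2]{GG}.
\end{enumerate}
\end{lemma}

The exponents $\omega(\alpha)$ refer to bilinear algorithms over $\mathbb Q$. They do not change if we pass to $\mathbb C$ or permute the three dimensions~\cite{BCS}. Clearly $\omega(\alpha)\ge2$, and cutting the thin matrix into pieces shows that $\omega(\alpha)-\alpha$ is nonincreasing. It is known that $\omega<2.372$~\cite{ADVXXZ} and $\mu<0.529$~\cite{LGU}. The preprints~\cite{OpenAI,Uzn} give $\omega(\alpha)\le1+\alpha+\frac1{4\alpha}$ for $\frac12\le\alpha\le1$, hence $\omega\le\frac94$ and $\mu=\frac12$.

\section{Packing toolbox}

A \emph{packed vector} stores nonnegative integers in consecutive $\phi$-bit fields of one long integer. The techniques of this section are classical, but we need them in a specific form.

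\begin{lemma}\label{lem:vector}
Let $\phi=\cO(w)$, let all entries and scalars have at most $\phi/3$ bits, and let the vector of ones be available. In time linear in the number of words of a packed vector, we can add two vectors, multiply by a scalar, mask the entries that are at least a given scalar, and divide all entries by a scalar, rounding down.
\end{lemma}

\begin{proof}
To compare, set the top bit of every field, subtract the scalar from all fields, and inspect the top bits. To divide, use $\lfloor y/d\rfloor=\lfloor y\lceil2^{2\gamma}/d\rceil/2^{2\gamma}\rfloor$, valid for $0\le y<2^\gamma$ and $0<d<2^\gamma$~\cite{GM}. This is one multiplication, one shift and one mask. The rest is immediate.
\qed
\end{proof}

The next lemma must have no factors of $\log w$, because $w$ is not bounded in terms of $n$.

\begin{lemma}\label{lem:product}
Let $K$ be a power of two and $\log K\le\phi=\cO(w)$. Let $A,A'$ be $K\times K$ matrices packed row by row in $\phi$-bit fields, and suppose that the entries of $A^TA'$ also fit in $\phi$ bits. Then $A^TA'$ can be computed, in the same format, in time $\cO(K^\epsilon(1+K^\omega\phi/w))$.
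\end{lemma}

\begin{proof}
Choose constants $a,b$ with $2a\le b$ and $b+1\le(\omega+\epsilon)a$ such that for $2^a\times2^a$ matrices we have $A^TA'=\sum_{i<2^b}\lambda_i(A)\lambda_i'(A')M_i$, with rational linear forms $\lambda_i,\lambda'_i$ and constant matrices $M_i$. Let $U(A)$ and $V(A')$ be the polynomials of degree less than $2^b$ whose values at $i$ are $\lambda_i(A)$ and $\lambda'_i(A')$. Let $Z(R)=\sum_iR(i)M_i$. Then $A^TA'=Z(U(A)V(A'))$. We scale the linear maps $U,V,Z$ to make them integral, which multiplies the result by a constant $\Delta$. For $d=\lceil\frac1a\log K\rceil$ and matrices padded with zeros to size $2^{ad}$, the $d$-th tensor power of this identity reads
$$\Delta^d\cdot A^TA'=Z^{\otimes d}\bigl(U^{\otimes d}(A)\cdot V^{\otimes d}(A')\bigr),$$
where the inner product is that of two polynomials in $d$ variables.

We keep every object in an array of $2^{(b+1)d}=\cO(K^{\omega+\epsilon})$ fields, indexed by $d$ groups of $b+1$ bits. A group holds either the exponent of one variable, or one $a$-bit digit of the row number and one of the column number. Intermediate values have $\cO(\phi+d)=\cO(\phi)$ bits, so we widen the fields by a constant power of two. To avoid signs, each array is kept as a difference of two nonnegative ones. An array occupies $M=\cO(1+K^{\omega+\epsilon}\phi/w)$ words.

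The mask of all fields with a given index bit set is built by doubling. With these masks, a constant number of masked shifts, scalar multiplications and additions suffices to exchange two index bits, or to apply a constant matrix along one group. Widening the fields amounts to inserting low-order index bits. Therefore padding with zeros and $\cO(\log K)$ exchanges convert between the input layout and ours. Each tensor power is applied one group at a time.

All exponents in the product of the two polynomials are below $2^{b+1}$, so this product is obtained by multiplying the arrays as integers. The Toom-Cook method~\cite{Knuth} does that in time $\cO(M^{1+\epsilon})$. Finally, we subtract the negative part and divide the resulting long integer by $\Delta^d$. As $M=K^{\cO(1)}$, the bound follows.
\qed
\end{proof}

For less regular computations we simulate a concurrent-read exclusive-write PRAM, using packed sorting in the manner of Albers and Hagerup~\cite{AH}. The state of the PRAM is stored in \emph{slices}: one long integer holds a fixed bit of a fixed register of all processors, or a fixed bit of all memory cells.

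\begin{lemma}\label{lem:pram}
Let $\kappa\ge\log P$. One step of a PRAM with $P$ processors and $P$ cells of $\cO(\kappa)$ bits can be simulated in time $(1+P/w)\kappa^{\cO(1)}$.
\end{lemma}

\begin{proof}
A local instruction is a Boolean circuit of size $\kappa^{\cO(1)}$, which we evaluate on the slices with bitwise operations. A layer of the bitonic sorting network compares each record $i$ with record $i\oplus2^j$, so it consists of masked shifts and a local computation. Thus we can sort $\cO(P)$ records within the stated time. To read, we sort the requests together with the cells by address, copy each cell to the requests following it in $\cO(\log P)$ rounds of doubling, and sort back. Writing is similar, with the request placed just before its cell. Masks and processor numbers are built by doubling.
\qed
\end{proof}

\section{Constructing a splicing system}

Our strings are now infinite in both directions. For real $y$ we read $X[y]$ as $X[\lfloor y\rfloor]$, and intervals are half-open intervals of reals.

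\begin{definition}
A splicing system has nodes $1,2,\ldots$, and node $j$ derives a string $X_j$. A \emph{leaf} derives a string repeating one letter. An \emph{inner} node $j$ has a left arc $j^-$ and a right arc $j^+$. Every arc $e$ has a head $h_e$ and an integer shift $o_e$, and
$$X_j[y]=X_{h_e}[y+o_e],\quad\text{where $e=j^-$ if $y<0$, and $e=j^+$ if $y\ge0$.}$$
We require $h_e<j$, except that $j^+$ may be a \emph{loop} with head $j$ and shift $-p$, for a \emph{period} $p\ge1$. Arcs into leaves have shift $0$.
\end{definition}

\begin{lemma}\label{lem:construct}
Put $t[y]=\#$ for $y<0$. In time $\cO(n)$ we can build a splicing system in which every phrase, with start $b$ and length $\lambda$, has a node $j$ such that $X_j[y]=t[b+y]$ for all $y<\lambda$. All shifts are at most $N$ in absolute value, and loops arise only from self-referential copies.
\end{lemma}

\begin{proof}
Create leaves for $\#$ and for the explicit letters, and then one inner node $j$ for each phrase, from left to right. Let the previous phrase have start $b'$ and node $j'$. The arc $j^-$ goes to $j'$ with shift $b-b'$, or to the leaf $\#$ for the first phrase. For an explicit letter, $j^+$ goes to its leaf. For a copy from distance $d\ge\lambda$, it goes to $j'$ with shift $b-b'-d$. For a copy from distance $d<\lambda$, it is a loop with period $d$. The claim follows by induction.
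\qed
\end{proof}

From now on $n$ denotes the number of nodes, which changes it by a constant factor. At \emph{scale} $\rho>0$, node $j$ has radius $r_j=(8n-j)\rho$ and \emph{window} $W_j=[-r_j,r_j)$. Its arcs have the \emph{half-windows} $W_{j^-}=[-r_j,0)$ and $W_{j^+}=[0,r_j)$. Thus $7n\rho\le r_j<8n\rho$, and $r_h\ge r_j+\rho$ for $h<j$. This slack will absorb rounding errors.

\begin{definition}
A system is \emph{$\rho$-confined} if at scale $\rho$ we have $W_e+o_e\subseteq W_{h_e}$ for every arc $e$ with an inner head. Two systems on the same nodes \emph{agree} at scale $\rho$ if, for every $j$, their strings $X_j$ coincide on $W_j$.
\end{definition}

In a $\rho$-confined system all shifts are $\cO(n\rho)$. The system of Lemma~\ref{lem:construct} is $\rho$-confined for every $\rho\ge N$. Our goal is to bring the scale down to about $m$.

\begin{lemma}\label{lem:finish}
Let $\rho$ be an integer with $m\le\rho\le4m$. Given a $\rho$-confined system that agrees at scale $\rho$ with the one from Lemma~\ref{lem:construct}, we can detect an occurrence of $s$ in $t$ in time $\cO(n\log^2n+m)$.
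\end{lemma}

\begin{proof}
For each phrase, with node $j$ and length $\lambda$, consider the fragment of $X_j$ on $[-m,\min(m,\lambda))$. It is a substring of $\#^mt$. The leftmost occurrence of $s$ cannot lie inside a copy. So it either ends with an explicit letter, or starts before the copy in which it ends. In both cases it lies in one of these fragments.

Write down the windows of the inner nodes in increasing order, and after them the fragments, separated by $\#$. By confinement, each half-window is a piece of an earlier window, a run of one letter, or a periodic continuation of the half-window just before it. With doubling, each takes $\cO(\log(nm))$ phrases without self-references. Each fragment is one more copy. Lemma~\ref{lem:known}(b) gives an SLP of size $\cO(n\log^2(nm))$. Cutting along one path of its derivation tree, we keep only the suffix formed by the fragments, and apply Lemma~\ref{lem:known}(c). Finally, $n\log^2(nm)=\cO(n\log^2n+m)$.
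\qed
\end{proof}

Fix a $\rho$-confined system and a scale $\rho'\le\rho$, and let primes refer to scale $\rho'$. Consider an interval $I\subseteq W_h$ at an inner node $h$. If $I$ lies on one side of $0$, then $I\subseteq W_f$ for an arc $f$ of $h$, and $I$ may \emph{move} along $f$, becoming the interval $I+o_f$ at node $h_f$. A move preserves the string spelled by the interval. By confinement, the interval stays inside a window unless it reaches a leaf.

A loop $j^+$ with period at most $r'_j$ is \emph{kept}. For every other arc $e$, leaving a node $j$, a \emph{walk} starts with the interval $W'_e$ at $j$ and moves it along $e$. If $e$ is a loop, the interval is now negative, and we immediately move it along $j^-$. From then on the walk has a state $(h,x)$ with $h<j$, meaning that its interval $W_e'+x$ is at node $h$. The walk may \emph{stop} if $h$ is a leaf or $W'_e+x\subseteq W'_h$.

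\begin{lemma}\label{lem:walk}
Suppose that all walks have stopped. Give each arc, except for the kept loops, the final state of its walk as the new head and shift (with shift $0$ at a leaf). The new system is $\rho'$-confined and agrees with the old one at scale $\rho'$.
\end{lemma}

\begin{proof}
Confinement is the stopping condition, or the condition for keeping a loop. Let $X'_j$ be the new strings and use induction on $j$. If $y\in W'_e$ and the walk of $e$ stopped in $(h,x)$, then $X'_j[y]=X'_h[y+x]=X_h[y+x]=X_j[y]$. For a kept loop with period $p$ and $y\in W'_{j^+}$ we have $y-p\in W'_j$. So induction on $\lfloor y\rfloor$ gives $X'_j[y]=X'_j[y-p]=X_j[y-p]=X_j[y]$.
\qed
\end{proof}

Walks can be steered by approximations, using the following \emph{test}.

\begin{lemma}\label{lem:test}
Let a walk from $j$ have the interval $[a,a+r'_j)$ at an inner node $h$, and let $|\tilde a-a|\le\rho'/4$. If $\tilde a\ge\rho'/2$, it may move along $h^+$. If $\tilde a+r'_j\le-\rho'/2$, it may move along $h^-$. Otherwise it may stop.
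\end{lemma}

\begin{proof}
The first two cases are clear. In the third, $a<\rho'$ and $a+r'_j>-\rho'$. Hence the interval lies in $[-r'_j-\rho',r'_j+\rho')\subseteq W'_h$.
\qed
\end{proof}

\section{Shrinking a splicing system}

We begin with an algorithm for all parses, and then speed it up for parses without self-references.

Assume $L\ge\sqrt n$. Let $k$ be the power of two in $[\sqrt n,2\sqrt n)$, and let $\ell=\lceil L/k\rceil$. Divide the nodes into at most $k$ \emph{blocks} of at most $k$ consecutive nodes.

\begin{lemma}\label{lem:group}
Let $\rho'\le\rho\le2N$ be powers of two with $\rho\le2^\ell\rho'$. Given at most $k$ walks that are in one block, we can continue each until it stops or leaves the block, and compute their exact states, in time $\cO(k^{\omega-1+\epsilon})$.
\end{lemma}

\begin{proof}
For a loop with period $p$ define its \emph{stride} $P$. It is $p$ if $p>\rho'/8$, and otherwise the number of the form $2^cp$ in $(\rho'/8,\rho'/4]$. Let $Q=2^{\ell+8}n$, and let $u$ be the largest power of two, possibly fractional, not exceeding $\rho'/(16kQ)$. Round the shifts and strides of the block, and the left endpoints $a$ of the intervals, down to multiples of $u$. Tildes denote the rounded values.

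\emph{Finding the moves.} Visit the inner nodes $h$ of the block in decreasing order, and do the following for all walks currently at $h$.
\begin{enumerate}
\item If $h^+$ is a loop and $\tilde a\ge\rho'/2$, decrease $\tilde a$ by $q\tilde P$, where $q=\lfloor(\tilde a-\rho'/2)/\tilde P\rfloor+1$. This stands for $qP/p$ moves along the loop.
\item Apply the test. Stop, or move and add the rounded shift to $\tilde a$.
\end{enumerate}
If $h^+$ is a loop, then $\tilde a<\rho'/2$ after the first step. So the second step always stops the walk or takes it to a smaller node.

We claim that the error in $\tilde a$ never exceeds $\rho'/4$. While this holds, $\tilde a-\rho'/2<8n\rho$ and $\tilde P\ge\rho'/16$, so $q\le Q$. Thus each node adds at most $(Q+1)u$ to the error, and the total is at most $u+k(Q+1)u\le\rho'/4$. The tests are therefore valid. In the first step $\tilde a-(q-1)\tilde P\ge\rho'/2$, so $a-(q-1)P\ge\rho'/4$. If $P=p$, all $q$ moves start from a nonnegative endpoint and are legal. Otherwise $P\le\rho'/4$, so $a-qP\ge0$, and all $qP/p$ moves are legal.

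All rounded values are $\cO(n\rho)$, so in units of $u$ they have $\cO(\ell+\log n)$ bits. Take a sufficiently large $\beta=\Theta(\ell+\log n)$ and put $\phi=3\beta$. We keep the current nodes, the radii $r'_j$, and the values $\tilde a$ (plus a common bias) in packed vectors with one field per walk. These have $k\phi=\cO(L+k\log n)=\cO(w\log n)$ bits. By Lemma~\ref{lem:vector} a node is processed in time $\cO(\log n)$. As a byproduct we get the packed rows of a matrix $C$, where $C[f,g]\le Q$ says how many times the shift of arc $f$ was added for walk $g$. Here the shift $o_f$ of a loop is taken to be $-P$.

\emph{Performing the moves.} We must add $\sum_fC[f,g]\,o_f$ to the exact state of each walk $g$. Treat positive and negative shifts separately, so assume $o_f\ge0$. Write $o_f=\sum_{i=0}^22^{i\beta}o_f^{(i)}$, where $o_f^{(i)}$ keeps every third digit of $o_f$ in base $2^\beta$ and is obtained by a shift and a mask. Then $o_f^{(i)}$ is itself a packed vector with $\cO(L/\beta+1)=\cO(k)$ entries below $2^\beta$. Let $A_i$ be the matrix with rows $o_f^{(i)}$. The entries of $C^TA_i$ are below $2kQ2^\beta\le2^\phi$. Hence row $g$ of $C^TA_i$, read as one integer, equals $\sum_fC[f,g]\,o_f^{(i)}$. We need six such products of size $\cO(k)$. Since $\phi/w=\cO(\frac1k\log n)$, Lemma~\ref{lem:product} computes them in the claimed time.
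\qed
\end{proof}

\begin{theorem}\label{thm:general}
For every $\epsilon>0$, given any LZ parse of size $n$, self-referential or not, and a pattern of length $m$, we can decide deterministically in time $\cO(n^{(\omega+1)/2+\epsilon}+m)$ whether the pattern occurs in the text.
\end{theorem}

\begin{proof}
If $L<\sqrt n$, use Lemma~\ref{lem:known}(a). Otherwise build the system of Lemma~\ref{lem:construct}. We lower the scale from $2^L$ to the power of two in $[m,2m)$ in at most $k$ phases, each dividing it by at most $2^\ell$. In a phase we start all walks and put them on the lists of their blocks. Then we visit the blocks in decreasing order. The list of a block is cut into groups of $k$ walks, the last one possibly smaller, and Lemma~\ref{lem:group} is applied to each group. Walks that leave the block are put on later lists. When all walks have stopped, we apply Lemma~\ref{lem:walk}. After the last phase we apply Lemma~\ref{lem:finish}.

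Fix an arc. Its walk in one phase resumes at the node where the previous one stopped, and the node never increases. So over all phases the arc is put on a list at most $k$ times because a phase begins, and at most $k$ times because it enters a new block. This gives at most $2n\cdot2k/k$ full groups. There is also at most one smaller group for each phase and block, so there are $\cO(n)$ groups in total. The time before Lemma~\ref{lem:finish} is $\cO(nk+nk^{\omega-1+\epsilon})=\cO(n^{(\omega+1)/2+\epsilon})$.
\qed
\end{proof}

For the rest of this section there are no loops, so $L=\cO(n)$. We would like to use larger matrix products and shorter approximations. To this end we lower the scale in small steps. The key observation is that a long interval has no real choice of where to go.

\begin{lemma}\label{lem:successor}
Consider a $\rho$-confined system without loops. For an arc $f$ with an inner head, let $c_f=4n\rho$ if $f$ is a right arc and $c_f=-4n\rho$ otherwise. Let the \emph{successor} $\sigma(f)$ be the arc of $h_f$ on the side of $c_f+\tilde o_f$, where $|\tilde o_f-o_f|<\frac23n\rho$. If an interval of length at least $\frac{14}3n\rho$ moves along $f$ and then moves again, the second move is along $\sigma(f)$.
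\end{lemma}

\begin{proof}
The interval lies in $W_f$, which is shorter than $8n\rho$. So it contains all points at distance less than $\frac23n\rho$ from $c_f$. After the first move it contains $c_f+\tilde o_f$, and to move again it must lie on one side of $0$.
\qed
\end{proof}

Let $\rho_0$ be the power of two in $[2m,4m)$, and put $\rho_1=\frac32\rho_0$ and $\rho_{i+2}=2\rho_i$. Then $\rho_i\ge\frac23\rho_{i+1}$. Let $T$ be the power of two in $[2L,4L)$, so that $\rho_T\ge N$. For a power of two $k\le T$ put
$$\delta(i,k)=\frac{\rho_i}{4n\,(2n)^{\log k}}.$$

We define a task $\textsc{Shrink}(i,k)$. Its input consists of the heads of a $\rho_{i+k}$-confined system and approximations of the shifts. The approximations have error at most $\delta(i,k)$ and are multiples of the power of two in $(\frac14\delta(i,k),\frac12\delta(i,k)]$. So each has $\cO(k+\log^2n)$ bits.

The output is, for every arc $e$, a path $\pi_e$ in the input system that begins with $e$, given as a list of arcs. Replace every $e$ by an arc to the last node of $\pi_e$, whose shift is the sum of the exact shifts on $\pi_e$, or $0$ if that node is a leaf. We require the result to be $\rho_i$-confined and to agree with the input at scale $\rho_i$. Let $D_e$ be $h_e$ minus the last node of $\pi_e$, and call $D=\sum_eD_e$ the \emph{drop}. Note that $\pi_e$ has at most $\min(n,1+D_e)$ arcs.

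We say that a computation takes \emph{work} $W$ if it takes $\tO(1)$ steps on a PRAM with $\tO(W)$ processors and cells of $\cO(\log n)$ bits. For $W=n^{\cO(1)}$, Lemma~\ref{lem:pram} turns this into time $\tO(1+W/w)$. Prefix sums, sorting, allocating processors, and adding long integers take linear work in this sense~\cite{JaJa}. If the number of processors depends on the data, it is computed first and read off by the RAM.

\begin{lemma}\label{lem:base}
$\textsc{Shrink}(i,1)$ takes work $n+D$.
\end{lemma}

\begin{proof}
We run the walks from scale $\rho_{i+1}$ to scale $\rho_i$, steered by the test. This is valid, because a sum of at most $n$ shifts has error at most $n\delta(i,1)=\rho_i/4$. By Lemma~\ref{lem:walk} the traversed paths form a correct output.

The intervals have length at least $7n\rho_i\ge\frac{14}3n\rho_{i+1}$. By Lemma~\ref{lem:successor} the path of $e$ is therefore a prefix of $e,\sigma(e),\sigma^2(e),\ldots$ We tabulate $\sigma^{2^p}$ for all $p\le\log n$. In round $p=0,1,\ldots$, each walk that has not yet stopped gets $2^p$ processors. They list the first $2^p$ arcs of its sequence, compute the prefix sums of the approximate shifts, and look for the first prefix that ends in a leaf or at which the test says to stop. A walk taking part in round $p>0$ has more than $2^{p-1}$ arcs, so a round uses $\cO(n+D)$ processors.
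\qed
\end{proof}

\begin{lemma}\label{lem:sums}
Let $L=\cO(n^\alpha)$ with $0<\alpha\le1$, let $k\le T$, and put $B=\lceil nk/T\rceil$. Given paths $\pi_e$ with drop $D$ and an $\tO(k)$-bit integer on every arc, the sums along all paths can be computed with work $(D/B^2+n/B)\,B^{\omega(\alpha)+\epsilon}$.
\end{lemma}

\begin{proof}
Treating the signs separately, assume that the integers are nonnegative. Divide the nodes into blocks of size $B$. The arcs of $\pi_e$ leave nodes from at most $D_e/B+3$ blocks. For each of these blocks form a zero-one row of length $2B$, marking the arcs of the block that lie on $\pi_e$. Sort all $\cO(D/B+n)$ rows by block, and cut the rows of each block into groups of at most $B$. There are $\cO(D/B^2+n/B)$ groups.

Multiply each group by the $2B\times\tO(k)$ matrix holding the bits of the integers of its block. We have $B^\alpha\ge n^\alpha k/T=\Omega(k)$, so this amounts to $\tO(1)$ products of a $B\times B$ matrix by a $B\times B^\alpha$ matrix. Fix a bilinear algorithm with exponent at most $\omega(\alpha)+\epsilon$, clear its denominators, and run its recursion breadth first. There are $\cO(\log B)$ layers, each with $\cO(B^{\omega(\alpha)+\epsilon})$ integers of $\cO(\log n)$ bits. So one product takes work $B^{\omega(\alpha)+\epsilon}$.

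Adding up the resulting rows of $\pi_e$, we learn for each bit position how many integers on $\pi_e$ have this bit set. These counts have $\cO(\log n)$ bits, so the required sum is a sum of $\cO(\log n)$ long integers. Everything besides the products is linear in the sizes of their inputs and outputs.
\qed
\end{proof}

\begin{theorem}\label{thm:fast}
Fix $\epsilon>0$ and $0<\alpha\le1$. Given an LZ parse of size $n$ without self-references, with $\log N=\cO(n^\alpha)$, and a pattern of length $m$, we can decide deterministically whether the pattern occurs in the text in time
$$\cO\left(\frac{n^{\omega(\alpha)+\epsilon}}{\log N}+m\right).$$
Consequently, time $\cO(n^{1+\mu+\epsilon}+m)$ suffices for all parses without self-references.
\end{theorem}

\begin{proof}
For $k>1$ we solve $\textsc{Shrink}(i,k)$ as follows.
\begin{enumerate}
\item Round the approximations and call $\textsc{Shrink}(i+k/2,k/2)$. It returns paths $\pi^1_e$, which define a $\rho_{i+k/2}$-confined system.
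\item Approximate the shifts of this system by summing our approximations along the paths $\pi^1_e$, using Lemma~\ref{lem:sums}. Use $0$ for paths ending in leaves.
\item Round the sums and call $\textsc{Shrink}(i,k/2)$. It returns paths $\pi^2_e$.
\item Obtain $\pi_e$ by substituting $\pi^1_f$ for every arc $f$ of $\pi^2_e$.
\end{enumerate}
Both calls tolerate an error of at least $2n\delta(i,k)$. Before rounding, the error is at most $n\delta(i,k)$, and rounding adds at most half of the tolerance. So the calls get valid inputs. The paths $\pi_e$ define the same system as the paths $\pi^2_e$, so the output is correct. The drop $D$ of the call is the sum of the drops of its two subcalls. Rounding and substitution take work $nk+D$.

We run $\textsc{Shrink}(0,T)$ on the system of Lemma~\ref{lem:construct}. Then we apply Lemma~\ref{lem:sums} once more, with $k=T$, to the exact shifts, and finish by Lemma~\ref{lem:finish}. Converting the input and the output takes time $\tO(n)$. Indeed, the concatenated shifts already form a slice of an array of one-bit cells, and the heads can be converted bit by bit.

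Fix $k$. There are $T/k$ calls with this $k$. Heads only decrease, so their drops sum to at most $2n^2$. Also $T/k=\cO(n/B)$, because $BT/k\le n+T=\cO(n)$. Hence Lemma~\ref{lem:sums} contributes work
$$\cO\left(\frac{n^2}{B^2}\,B^{\omega(\alpha)+\epsilon}\right)=\cO(n^{\omega(\alpha)+\epsilon}),$$
as $B\le n$ and $\omega(\alpha)\ge2$. All other steps, including Lemma~\ref{lem:base}, contribute $\cO(nT+n^2)=\cO(n^2)$. Each call keeps its own arrays, which are not touched while its subcalls run. There are $\cO(T)$ calls and $\cO(\log n)$ values of $k$, so the time before Lemma~\ref{lem:finish} is $\tO(n+n^{\omega(\alpha)+\epsilon}/w)$. Since $n=\cO(n^2/L)$, the first claim follows.

For the second claim, use Lemma~\ref{lem:known}(a) if $L\le n^\mu$. Otherwise take a fixed grid in $[\mu,1]$ with step at most $\epsilon$, containing both ends, and pick its smallest $\alpha$ with $L\le n^\alpha$. The exponent is at most $\omega(\alpha)-\alpha+2\epsilon\le\omega(\mu)-\mu+2\epsilon=1+\mu+2\epsilon$.
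\qed
\end{proof}

\section{Processing with longer words}

Lemma~\ref{lem:successor} also yields a parallel algorithm with depth polylogarithmic in $N$. By Lemma~\ref{lem:pram}, longer words then give linear time, also for moderately compressible texts.

\begin{theorem}\label{thm:wide}
There is a constant $c$ such that, for any LZ parse, we can detect an occurrence of the pattern deterministically in time $\cO\bigl(n+m+(1+\frac{n+m}w)\log^cN\bigr)$. This is $\cO(n+m)$ if $w$ and $n+m$ are at least $\log^cN$.
\end{theorem}

\begin{proof}
For every phrase, with start $b$, we find the longest suffix of $t[0\twodots b)$ and the longest prefix of $t[b\twodots N)$ that occur in $s$, together with their positions in $s$. As in Lemma~\ref{lem:finish}, $s$ occurs in $t$ exactly when it occurs in the concatenation of one of these pairs. This is checked by Lemma~\ref{lem:known}(d).

We compute the pairs in $L^{\cO(1)}$ steps on a PRAM with $(n+m)L^{\cO(1)}$ processors and cells of $\cO(L)$ bits, and apply Lemma~\ref{lem:pram}. Each of the $\cO(n+m)$ input and output numbers is moved into or out of a packed vector in constant time. A packed vector is converted to slices, or back, by exchanging index bits as in Lemma~\ref{lem:product}.

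\emph{The pattern.} By the doubling method of~\cite{KMR} we build the suffix array of $s$ and name its substrings whose length is a power of two. Now one processor can, by binary search, locate in $s$ a letter or a concatenation of two substrings of $s$ in $L^{\cO(1)}$ steps. By repeated doubling it can also locate a run of one letter, which deals with all intervals that reach a leaf below.

\emph{The text.} Split each self-referential copy into $\cO(L)$ ordinary copies of doubling lengths. Build the system of Lemma~\ref{lem:construct} using prefix sums, and let $\nu=\cO(nL)$ be its number of nodes, which replaces $n$ in the radii. Let $\rho_0$ now be the power of two with $1\le\nu\rho_0<2$. Put $\rho_1=\frac32\rho_0$, $\rho_{i+2}=2\rho_i$, and $\theta_i=7\nu\rho_{i-1}\ge\frac{14}3\nu\rho_i$. Starting from the first $i$ with $\rho_i\ge N$ and going down, we compute $\rho_i$-confined systems $S_i$.

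To \emph{slide} an interval in $S_i$ means to move it until it reaches a leaf or has $0$ in its interior. An interval of length at least $\theta_i$ follows successors, by Lemma~\ref{lem:successor}. For every arc $f$ and every $p$, consider the first $2^p$ arcs of $f,\sigma(f),\ldots$ We tabulate the next arc, their total shift, and the range of positions that move along exactly these arcs. The range is an interval, and the entries for $p+1$ follow from two entries for $p$. With these tables one processor slides such an interval in $\cO(\log\nu)$ steps. Sliding all half-windows of scale $\rho_{i-1}$ gives $S_{i-1}$, by Lemma~\ref{lem:walk}.

\emph{Queries.} A level-$i$ query gives an interval $J$ with integer endpoints inside a window of scale $\rho_i$, and asks to locate its string in $s$ if it occurs there. For $i=0,1,\ldots$ we store, for every half-window, its longest part adjacent to $0$ that occurs in $s$. On level $0$ a window has $\cO(1)$ letters, each copied from an earlier window or a leaf. We find all of them by pointer jumping and answer queries directly. On level $i>0$ there are three cases.
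\begin{enumerate}
\item $J$ lies in a half-window and $|J|\le\theta_i$. Extend it within the half-window to length $\theta_i$ and slide it. It ends at a leaf or inside a window of scale $\rho_{i-1}$, so one query on level $i-1$ remains.
\item $J$ has $0$ in its interior. Compare its two sides with the stored parts, and locate their concatenation.
\item $J$ lies in a half-window and $|J|>\theta_i$. Slide it, reaching a leaf or case~2.
\end{enumerate}
Any $J$ inside a half-window splits into two intervals of length at most $6\nu\rho_{i-1}+1\le\theta_i$. So the stored parts of level $i$ are found by binary search using only case~1. A query makes at most one recursive call, and so takes $L^{\cO(1)}$ steps. On the top level the window of the last node contains the whole text, and binary search gives the required pairs.
\qed
\end{proof}

\section{Conclusions}

We finish by showing that, for words of $\Theta(\log N)$ bits, the exponents are unlikely to be improved. Fix $0<\alpha\le1$ and let $c=\lceil v^\alpha\rceil$. In the \emph{lopsided triangle problem} we get a tripartite graph with $|V_1|,|V_2|\le v$, $|V_3|\le c$, and at most $vc$ edges between $V_1$ and $V_2$. We must decide if it has a triangle. Trying every such edge with every vertex of $V_3$ takes time $\cO(v^{1+2\alpha})$, and matrix multiplication takes time $\cO(v^{\omega(\alpha)+\epsilon})$.

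We know of no algorithm polynomially faster than both. Abboud \emph{et al.}~\cite{ABFK} conjecture that there is none for the all-edges variant, which is a weaker assumption than hardness of detection. The recent algorithm of Alman and Vassilevska Williams~\cite{AVW} goes below $v^2$ when $c$ is a small power of $v$, but there $v^{1+2\alpha}$ is much smaller anyway.

Our reduction treats text positions as vectors, an idea used in earlier lower bounds for compressed strings~\cite{ABBK,VY}. Hardness of other queries on compressed strings was derived from Boolean matrix multiplication in~\cite{DK}.

\begin{theorem}\label{thm:lower}
Let $0<\alpha\le1$ and $\tau\ge1$. Suppose that patterns of length $2$ can be detected in time $\cO(n^\tau)$, using $\Theta(\log N)$-bit words, in texts given by parses without self-references with $\log N=\Theta(n^\alpha)$. Then the lopsided triangle problem can be solved in expected time $v^{\tau+\alpha}\log^{\cO(1)}v$ using $\cO(\log v)$-bit words.
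\end{theorem}

\begin{proof}
Partition $V_2$ randomly into classes $U_1,\ldots,U_c$. Split the neighbours in $V_2$ of each $a\in V_1$ into as few \emph{bundles} as possible, each with at most one vertex per class. By the Chernoff bound, with probability at least $\frac12$ every $a$ with $d_a$ such neighbours has $\cO(d_a/c+\log v)$ bundles. We repeat until this happens, and then there are $\cO(v\log v)$ bundles.

Let $F$ be the power of two in $[2c+2,4c+4)$. Let $Y$ be the binary string of length $F^c$ with $Y[y]=1$ exactly when some digit of $y$ in base $F$ exceeds $F/2$. Then $Y=Y_c$, where $Y_0=0$ and $Y_i=Y_{i-1}^{F/2+1}\,1^{(F/2-1)F^{i-1}}$. By doubling, we write $1^{F^c}$ and then $Y_0,\ldots,Y_c$ using $\cO(c\log F)$ phrases.

Identify $V_3$ with a subset of $\{0,\ldots,c-1\}$. For a vertex $b\in V_1\cup V_2$, let $\chi(b)$ be the sum of $F^i$ over its neighbours $i\in V_3$. Put $Z_0=Y$. The string $Z_i$ is a concatenation of \emph{pieces}. First come one or more copies of $Z_{i-1}$. Then comes, for each $b\in U_i$, the rotation of $Z_{i-1}$ to the left by $\chi(b)$. We use the least number of plain copies that makes the number of pieces a power of two. A piece takes at most two phrases, so all $Z_i$ together take $\cO(v)$ phrases. Moreover, $\log|Z_c|=\cO(c\log v)$.

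For a bundle $S$ of $a$, let $\kappa_i$ be the number of the piece of $Z_i$ belonging to the vertex in $S\cap U_i$, or $0$ if there is none. Put $x_S=\frac F2\chi(a)+\sum_i\kappa_i|Z_{i-1}|$. Descending from $Z_c$ to $Z_0$, we get
$$Z_c[x_S]=Y\Bigl[\tfrac F2\chi(a)+\sum_{b\in S}\chi(b)\Bigr].$$
Here no carry occurs and no rotation wraps around, since every digit stays at most $F/2+c<F$. As $c<F/2$, digit $i$ exceeds $F/2$ exactly when $i$ is adjacent both to $a$ and to a vertex of $S$. We end the text with $Z_c[x_S]\#$ for each bundle $S$, which takes one triple per bundle. The pattern $1\#$ occurs if and only if there is a triangle.

Every other copy can be turned into a triple by spelling out its last letter. This letter is either known from an earlier string or equal to $Y[\chi(b)-1]$. Finally, prepend explicit zeros and one long run of zeros, so that $n=\Theta(v\log^{1/\alpha}v)$ and $\log N=\Theta(c\log v)=\Theta(n^\alpha)$. All $|Z_i|$ are powers of two, so the parse is written in time $vc\log^{\cO(1)}v$. With fast integer arithmetic, and with the memory kept in a balanced search tree, one instruction of the assumed algorithm is simulated in time $c\log^{\cO(1)}v$.
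\qed
\end{proof}

By Lemma~\ref{lem:known}(a) and Theorem~\ref{thm:fast}, every $\tau>\min(1+\alpha,\omega(\alpha)-\alpha)$ is achievable. By Theorem~\ref{thm:lower}, any $\tau$ below this value would beat both triangle algorithms. For $\alpha=1$, an exponent below $\omega-1$ would detect triangles in arbitrary graphs polynomially faster than matrix multiplication. An $\cO(n+m)$ algorithm would detect them in time $v^2\log^{\cO(1)}v$.

Two gaps remain. For self-referential parses, the worst-case exponent lies between $1+\mu$ (conditionally) and $(\omega+1)/2$. And for $N$ polynomial in $n$ and words of $\Theta(\log n)$ bits, we can neither remove the logarithmic factor of~\cite{Gaw} nor prove that it is needed.

\end{document}
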